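\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{Rigid rational curves on elliptic Calabi-Yau 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Calabi-Yau 3-fold with a genus 1 fibration over a
nonsingular rational surface contains exponentially many rigid rational
curves of degree at most $d$. No genericity is assumed, and the curves are
counted without multiplicity. After flops, the result covers all simply
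connected Calabi-Yau 3-folds with a genus 1 fibration.

If the fibration is flat over a nonsingular rational surface, we also prove
a Runge theorem: every holomorphic disk in the 3-fold is a uniform limit of
disks lying on rigid rational curves.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Overview}
The Gromov-Witten/Pairs correspondence identifies two virtual counts of
curves on a Calabi-Yau 3-fold. It was proven for complete intersections by
Pandharipande and Pixton \cite{PP} and in general by Pardon \cite{Par}.
Virtual counts, however, say little about the curves which actually lie on a
given 3-fold. A large invariant may be carried by a single family, or by a
few curves with large multiplicities. The calculations of mirror symmetry
\cite{COGP} suggest that the number of rational curves should grow
exponentially with the degree. We prove an exponential lower bound for the
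actual curves on Calabi-Yau 3-folds fibered in curves of genus 1.

The curves are found as sections over rational curves $T$ in the base. A
section determines an integral class in the cohomology of the period lattice
along $T$. The argument has three steps:
\begin{enumerate}
\item[(i)] We allow the class to be real. A real class defines an open 3-fold,
an affine bundle over a neighborhood of $T$, and we show that some of these
3-folds contain rigid rational curves.
\item[(ii)] Real sections, unlike integral sections, can be made to meet over
any chosen point. We assemble them into rigid nodal curves.
\item[(iii)] Integral classes of large size give small deformations of the
open 3-fold. The nodal curves deform, the nodes are smoothed, and the
resulting curves map to the Calabi-Yau 3-fold.
\end{enumerate}

\subsection{Exponential growth}
A {\em Calabi-Yau 3-fold} here is a nonsingular complex projective 3-fold $X$
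with trivial canonical bundle. A rational curve in $X$ is {\em rigid} if its
normalization $\PP^1\to X$ is an immersion with normal bundle
$$\cO(-1)\oplus\cO(-1)\,.$$
Fix a polarization, and let $\mathsf{R}_X(d)$ be the number of rigid rational
curves in $X$ of degree at most $d$. The number is finite, since each rigid
curve is an isolated point of the moduli space of stable maps.

A {\em genus 1 fibration} is a surjection $\pi:X\to S$ to a normal projective
surface whose general fiber is a connected curve of genus 1. We do not require
a section, and the $j$-invariant may be constant.

\begin{Theorem}\label{growth}
Let $X$ be a Calabi-Yau 3-fold with a genus 1 fibration over a nonsingular
rational surface. There is a constant $c>0$ for which
$$\mathsf{R}_X(d)\ \geq\ e^{cd}$$
for all sufficiently large $d$.
\end{Theorem}

\subsection{Approximation}
Rational curves do not cover a Calabi-Yau 3-fold. Nevertheless, they can
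follow every holomorphic disk. Fix a metric on $X$.

\begin{Theorem}\label{runge}
Let $X$ be a Calabi-Yau 3-fold with a flat genus 1 fibration over a
nonsingular rational surface. Let $K\subset\C$ be a finite union of disjoint
closed disks, and let $u$ be a holomorphic map from a neighborhood of $K$ to
$X$. For every $\epsilon>0$, there is a morphism
$$\phi:\PP^1\to X$$
whose image is a rigid rational curve and which satisfies
$\mathrm{dist}(\phi,u)<\epsilon$ on $K$.
\end{Theorem}

For example, Theorems \ref{growth} and \ref{runge} apply to every nonsingular
hypersurface of bidegree $(3,3)$ in $\PP^2\times\PP^2$. For an arbitrary base,
we obtain the following result.

\begin{Theorem}\label{all}
Let $X$ be a simply connected Calabi-Yau 3-fold with a genus 1 fibration.
\begin{enumerate}
\item[(i)] The bound of Theorem \ref{growth} holds for a Calabi-Yau 3-fold
obtained from $X$ by flops.
\item[(ii)] If the fibration has a rational section, then every map $u$ as in
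Theorem \ref{runge} is a uniform limit on $K$ of morphisms $\PP^1\to X$.
\end{enumerate}
\end{Theorem}

\subsection{Earlier work}
Clemens \cite{Cl} and Katz \cite{Katz} constructed rigid rational curves of
unbounded degree on the general quintic. For fibered Calabi-Yau manifolds, the
existence of rational curves is due to Oguiso \cite{Og} in dimension 3 and to
Diverio, Fontanari, and Martinelli \cite{DFM} in general. In the genus 1 case,
their curves lie in fibers. Campana and Winkelmann \cite[Theorem 8.7]{CW}
found dense entire curves on elliptic Calabi-Yau 3-folds. Rational
multisections of elliptic $K3$ surfaces are studied in \cite{BT,CL}.
Approximation by algebraic curves {\em with interpolation} is studied in
\cite{BW,FL}. It forces rational connectedness, so Theorem \ref{runge} cannot
be improved by prescribing values.

Several ideas in the proofs are borrowed. The passage from a nondegenerate
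real Hodge class to nearby rational classes is Green's density criterion for
Noether-Lefschetz loci. It was applied to Calabi-Yau 3-folds by Voisin
\cite{Vo}. Noether-Lefschetz loci of elliptic surfaces appear in \cite{Cox},
and their role in counting curves on elliptic 3-folds appears in \cite{Gre}.
Combs are due to Koll\'ar, Miyaoka, and Mori, see \cite{Ko}. Runge theorems
were obtained by grafting bubbles in \cite{Don,Gou}, and gluing with bounds
independent of the number of pieces is used in \cite{Ts}.

\subsection{What is not proven}
The results fall short of the conjecture that every simply connected
Calabi-Yau 3-fold contains a rational curve. The fibration is essential, so we
obtain nothing in Picard rank 1. We do not determine the best constant $c$,
and we do not show that the Gromov-Witten invariants are enumerative.

\subsection{Plan of the paper}
Rational curves in the base along which the fibration varies as much as
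possible are found in Section \ref{base}. Rigid real sections over these
curves are constructed in Section \ref{real}. Theorem \ref{growth} is proven
in Section \ref{chains} by smoothing chains, and Theorem \ref{runge} is proven
in Section \ref{combs} by smoothing combs. Singular bases are treated in
Section \ref{flops}.

\section{Curves in the base}\label{base}

\subsection{Conventions}
In order to include Theorem \ref{all}, we work in a slightly more general
setting. An {\em admissible fibration} of $X$ consists of the following data:
\begin{enumerate}
\item[$\bullet$] a normal projective rational surface $S$ with rational
singularities, and a nonsingular open set $S^\circ\subset S$ with finite
complement,
\item[$\bullet$] a proper flat morphism $\pi:X^\circ\to S^\circ$ from an open
subset of $X$, with general fiber a connected curve of genus 1.
\end{enumerate}
We require the classes of very free rational curves in $S^\circ$ to span
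$N_1(S)_\Q$. A general deformation of a free curve misses any given finite set
\cite[II.3.7]{Ko}. We may therefore remove finitely many points from $S^\circ$
whenever convenient.

The fibration of Theorem \ref{growth} is admissible. Indeed, $N_1(S)$ is
spanned by rational curves, and a rational curve smooths to a very free curve
after suitably many very free curves are attached \cite[II.7]{Ko}. In Sections
\ref{base}--\ref{chains}, $\pi$ is any admissible fibration.

\subsection{Periods}\label{periods}
Let $\Omega$ be a holomorphic volume form on $X$. A local section $\eta$ of
$K_S$ determines a vertical vector field whose contraction with $\Omega$ is
$\pi^*\eta$. The field is nonzero wherever $\pi$ is a submersion. Denote its
time 1 flow by $\exp(\eta)$. We obtain a fiberwise action of the line bundle
$K_S$ on $X^\circ$.

Let $\Delta\subset S^\circ$ be the locus of singular fibers, which we may take
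to be a nonsingular curve. Away from $\Delta$, the action is transitive on
fibers. The stabilizers form a local system of lattices
$$\VV\subset K_S\,.$$
The local sections $\gamma$ of $\VV$ are holomorphic 2-forms, called
{\em periods}. At each point, $\VV_\R=\VV\otimes\R$ maps isomorphically to the
fiber of $K_S$. Sections of $\VV_\R$ will be called {\em flat}.

Over a general disk transverse to $\Delta$, the fibration is a nonsingular
surface with trivial canonical bundle. The surface is therefore relatively
minimal and has no multiple fiber. Kodaira's theory
\cite[V.7--V.12]{BHPV} gives the following facts near a general point of
$\Delta=\{x=0\}$:
\begin{enumerate}
\item[(a)] The map $\pi$ has local sections, and the periods are
$O(|x|^{-a})$ on sectors for some $a<1$.
\item[(b)] If $j$ is not constant along $\{x=0\}$, the fiber has type $I_0^*$,
and $x^{1/2}\gamma$ is holomorphic for every period $\gamma$.
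\item[(c)] If $j$ is constant on $S$, there is an exponent $0<a<1$ for which
$x^a\gamma$ generates $K_S$ for every period $\gamma\neq0$.
\end{enumerate}
The Eisenstein series of $\VV$ are algebraic sections
$$g_2\in H^0(S^\circ,K_S^{-4})\,,\ \ \ g_3\in H^0(S^\circ,K_S^{-6})\,,$$
and $\Delta$ is the zero set of $g_2^3-27g_3^2$.

\begin{Lemma}\label{mono}
No nonconstant map $\PP^1\to S$ through a very general point has trivial
monodromy for $\VV$.
\end{Lemma}

\begin{proof}
The maps $\PP^1\to S$ fall into countably many algebraic families on which the
preimage of $\Delta\cup(S\setminus S^\circ)$ is topologically locally trivial.
If the Lemma fails, there is a map
$$\PP^1\times D\to S\,,$$
where $D$ is a disk, with general fibers of bounded finite cardinality and
with trivial monodromy away from finitely many sections. The period ratio is
constant on each $\PP^1$ by Liouville's theorem. After shrinking $D$, the
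density $|\gamma|^2$ of a nonzero period is thus bounded by a multiple of the
covolume of $\VV$. The integral of the covolume over $S$ is a multiple of
$\int_X|\Omega|^2$, which is finite. So $\gamma$ pulls back to a square
integrable form, and extends to a nonzero holomorphic 2-form on
$\PP^1\times D$. No such form exists.
\end{proof}

\subsection{Deformations which preserve the fibration}
Let $\cF\subset T_{S^\circ}$ be the sheaf of vector fields which are tangent to
$\Delta$ and annihilate $j$. Equivalently, in a local trivialization of $K_S$,
a field $\xi$ lies in $\cF$ if
\begin{equation}\label{conn}
\xi(g_2)=4h g_2\,,\ \ \ \xi(g_3)=6h g_3
\end{equation}
for a holomorphic function $h$. Then $\xi(\gamma)=-h\gamma$ for all periods.
Hence $K_S$ carries a connection along $\cF$ for which $g_2$, $g_3$, and the
periods are horizontal. We may assume $\cF$ is locally free. If $j$ is not
constant, $\cF$ has rank 1. If $j$ is constant, $\cF=T_S(-\log\Delta)$.

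\begin{Lemma}\label{nopos}
For the general member $f$ of any component of the space of very free maps
$\PP^1\to S^\circ$, the bundle $f^*\cF$ has no summand of positive degree.
\end{Lemma}

\begin{proof}
Fix $p\in\PP^1$. Consider the variety of maps $f$ in the component together
with an isomorphism $f^*K_S\cong\cO(-\chi)$, and the morphism
$$\Psi: f\mapsto (f^*g_2,\,f^*g_3,\,f(p))\,.$$
By \eqref{conn}, a section of $f^*\cF(-p)$ lifts to a vector in the kernel of
$d\Psi$. If the Lemma fails, the general fiber of $\Psi$ has positive
dimension. We obtain a nonconstant family of maps, parameterized by a curve
$\Gamma$, with fixed forms $G_2=f^*g_2$ and $G_3=f^*g_3$ and with a fixed very
general value $f(p)=s$.

Resolve the rational map $\PP^1\times\overline\Gamma\dashrightarrow S$ to a
morphism $F$. By the rigidity lemma, there is an exceptional curve $R$ over a
point of $\{p\}\times\overline\Gamma$ whose image is a curve through $s$.
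The chosen isomorphisms give a rational section $\alpha$ of
$F^*K_S^{-1}\otimes\cO(-\chi)$ satisfying
$$F^*g_2=\alpha^4G_2\,,\ \ \ F^*g_3=\alpha^6G_3\,.$$
Neither discriminant vanishes at the generic point of $R$, so $\alpha$ has no
zero or pole along $R$. The periods along $R$ are then $\alpha^{-1}$ times a
fixed lattice, in contradiction with Lemma \ref{mono}.
\end{proof}

\begin{Proposition}\label{neg}
There is a very free map $f:\PP^1\to S^\circ$ with $H^0(f^*\cF)=0$.
\end{Proposition}

\begin{proof}
Call a very free map {\em good} if $f^*\cF$ has no positive summand. For good
$f$, evaluation at any $p\in\PP^1$ embeds $H^0(f^*\cF)$ as a subspace
$$W(f,p)\subset\cF_{f(p)}\,.$$
Let $k$ be the minimum of $h^0(f^*\cF)$ over all very free maps, and let $f$ be
a good map attaining the minimum. If $f'$ is good and $f'(p')=f(p)$, the union
smooths to a good map $f''$. By semicontinuity,
$$k\ \leq\ h^0(f''^*\cF)\ \leq\ \dim\, W(f,p)\cap W(f',p')\ \leq\ k\,.$$
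So $f''$ also attains the minimum, and $W(f,p)\subset W(f',p')$. In particular,
for minimizing $f$, the space $W(f,p)$ depends only on the point $f(p)$. These
spaces define a saturated subsheaf $W\subset\cF$ of rank $k$ which is trivial
on general minimizing curves. The class $c_1(W)$ has degree 0 on $f$ and on
$f''$, and hence on $f'$. Every very free curve deforms to a good curve which
meets a minimizing curve. By admissibility, $c_1(W)$ is numerically trivial.

Suppose $k=2$. Then $j$ is constant and $K_S+\Delta\equiv0$. By fact (c),
$$K_S+\sum a_i\Delta_i\equiv0\,,\ \ \ 0<a_i<1\,.$$
The two relations are incompatible on a very free curve, where $K_S$ has
negative degree.

Suppose $k=1$. Since $S$ is rational with rational singularities, $W$ is a
torsion line bundle on $S^\circ$. On a connected finite \'etale cover, $W$ is
generated by a vector field. Very free curves lift to the cover. So the
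minimal resolution of the corresponding normal cover of $S$ is a rational
surface, to which the field extends. The connected group of automorphisms
preserving $j$ and the preimage of $\Delta$ is then a nontrivial linear
algebraic group, and contains $\mathbb{G}_a$ or $\mathbb{G}_m$. Along a
general orbit, the fibers of $\pi$ are nonsingular with constant $j$. The
monodromy is trivial for $\mathbb{G}_a$, and becomes trivial after the cover
$t\mapsto t^{12}$ for $\mathbb{G}_m$. Lemma \ref{mono} is again contradicted.
We conclude $k=0$.
\end{proof}

\subsection{Continuous lifts}
Since $\pi$ need not have a section, a topological obstruction must be removed.

\begin{Lemma}\label{lift}
Let $f:\PP^1\to S^\circ$ be a map for which $f^{-1}(\Delta)$ is finite and
$f^*\VV$ has no nonzero global section. Suppose a lift of $f$ to $X$ is given
on a finite union of disjoint closed disks containing $f^{-1}(\Delta)$ in its
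interior. Let $\rho:\PP^1\to\PP^1$ be a cyclic cover, branched at two points
outside the disks, of sufficiently divisible degree. Then the pulled-back lift
extends to a continuous lift of $f\circ\rho$.
\end{Lemma}

\begin{proof}
Let $P$ be the complement of the open disks. The obstruction to extending the
lift lies in
$$H^2(P,\partial P;\VV)\cong H_0(P;\VV)\,.$$
The group is finite because $\VV$ is self-dual and has no invariants. Since
$\rho$ is totally ramified over a point of $P$, it induces a surjection of
fundamental groups and hence an isomorphism $\rho_*$ on $H_0$. Finally,
$\rho_*\rho^*$ is multiplication by the degree.
\end{proof}

Take $f$ as in Proposition \ref{neg} and transverse to $\Delta$. By fact (a), a
single-valued period would extend to a section of the negative bundle $f^*K_S$.
So Lemma \ref{lift} applies. The summands of $f^*\cF$ remain negative after a
cover. Let $T$ be a general small deformation of a cover of large degree. We
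obtain an immersed rational curve $T\to S^\circ$, transverse to $\Delta$, with
the following properties:
\begin{enumerate}
\item[$\bullet$] $H^0(\cF|_T)=0$ and $\chi=-K_S\cdot T\geq6$,
\item[$\bullet$] $T$ has a continuous lift to $X$ which is given by
holomorphic sections of $\pi$ near $\Delta$.
\end{enumerate}
The normal bundle of $T$ is
$$\cN=\omega_T\otimes K_S^{-1}\cong\cO(\chi-2)\,.$$
We fix a small ball $\cT$ about the general point $T$ of the deformation space.

\section{Real sections}\label{real}

\subsection{Affine bundles}\label{affine}
Let $B\to S^\circ$ be a nodal curve which is locally embedded, with nodes away
from $\Delta$. There is a germ of a surface $U\supset B$ mapping locally
isomorphically to $S$. We use finite open covers $\{U_\alpha\}$ whose overlaps
avoid $\Delta$ and the nodes, and refine them as needed.

A \v Cech cocycle $\theta$ with values in $K_S$ defines an affine bundle
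$$A(\theta)\to U\,.$$
A section of $A(\theta)$ is a cochain $\nu$ with
$\nu_\beta-\nu_\alpha=\theta_{\alpha\beta}$. Scaling the fibers identifies
$A(\theta)$ with $A(N\theta)$ for $N\neq0$. A cocycle is {\em real} if it takes
values in $\VV_\R$, and {\em integral} if it takes values in $\VV$. The
integral cocycles form a lattice in the finite dimensional space of real
cocycles.

Suppose $B$ has a continuous lift to $X$ given by holomorphic sections of $\pi$
near $\Delta$. For a fine cover, choose holomorphic sections $u_\alpha$ of
$\pi$ close to the lift. Then
$$u_\alpha=\exp(\tau_{\alpha\beta})\,u_\beta$$
for small sections $\tau_{\alpha\beta}$ of $K_S$. By smallness, $\tau$ is a
cocycle. For every integral cocycle $\lambda$, the formula
$\nu\mapsto\exp(\nu_\alpha)u_\alpha$ defines a local isomorphism
\begin{equation}\label{Exp}
\mathrm{Exp}:A(\tau+\lambda)\to X\,.
\end{equation}

Let $T\in\cT$. A {\em real section} is a section $\nu$ over $T$ of $A(\lambda)$
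for a real cocycle $\lambda$. A real cocycle has a class in
$$\Lambda_\R=H^1_c(T\setminus\Delta,\VV_\R)\,,$$
and a section exists precisely if the class lies in the kernel $\Lambda_0$ of
the natural map
$$\Phi:\Lambda_\R\to H^1(T,K_S)=H^0(\cN)^\vee\,.$$
The normal bundle of the image $C\subset A(\lambda)$ of $\nu$ is an extension
\begin{equation}\label{ext}
0\to K_S|_T\to\cN_C\to\cN\to0\,.
\end{equation}
The connecting map is a bilinear form $Q_\lambda(v,w)$ on $H^0(\cN)$. It depends
only on the product $vw$, and equals, up to sign, the derivative of
$\Phi(\lambda)$ as $T$ moves. We call $\nu$ {\em rigid} if $Q_\lambda$ is
nondegenerate or, equivalently, if $\cN_C\cong\cO(-1)\oplus\cO(-1)$.

\begin{Proposition}\label{rigid}
For $T\in\cT$, the map $\Phi$ is surjective, and there is a rigid real section
over $T$.
\end{Proposition}

The proof is given in Sections \ref{exactsec}--\ref{iso}.

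\subsection{Exact forms}\label{exactsec}
If $j$ is not constant, let $Z$ be the zero divisor of $\cF|_T\to\cN$. Since
$T$ is general and $\cN$ separates 2-jets, $Z$ is reduced and consists of points
of two kinds:
\begin{enumerate}
\item[(I)] simple tangencies, away from $\Delta$, with level curves of $j$,
\item[(II)] intersections with the components of $\Delta$ along which $j$ is not
constant.
\end{enumerate}
At the points of kind (II), $T$ is transverse to the level curves. As $\cF|_T$
has negative degree,
\begin{equation}\label{many}
|Z|\ \geq\ \chi-1\ =\ h^0(\cN)\,.
\end{equation}
If $j$ is constant, let $Z$ be empty.

The inclusion $\VV\subset K_S$ is a section $e$ of $\VV_\C^\vee\otimes K_S$. A
section $w$ of $\cN$ therefore gives a closed 1-form $we$ with values in
$\VV_\C^\vee$. Up to a constant, Serre and Poincar\'e duality are related by
$$\langle\Phi(\lambda),w\rangle=\langle\lambda,[we]\rangle\,,\ \ \
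[we]\in H^1(T\setminus\Delta,\VV_\C^\vee)\,.$$

\begin{Lemma}\label{exact}
Let $\varphi$ be a meromorphic section of $\cN$ with at most double poles at the
points of kind (I), at most simple poles at the points of kind (II), and no
other poles. Let $w\in H^0(\cN)$. If
$$\varphi e+\overline{we}=dh$$
on $T\setminus(\Delta\cup Z)$, then $\varphi=0$ and $w=0$.
\end{Lemma}

\begin{proof}
Let $(\,,)$ be the symplectic form on $\VV_\C^\vee$. Then $(h,e)$ is a
single-valued smooth section of $K_S$. In a local coordinate $t$ at each
puncture, we claim
\begin{equation}\label{est}
(h,e)=O(|t|^{-a})\ \ \text{for some } a<1\,.
\end{equation}
At a point of $\Delta\setminus Z$, fact (a) shows $h$ is bounded on sectors,
and \eqref{est} follows. At a point of kind (I), $h$ is a multiple of $e(0)/t$
plus a bounded term. At a point of kind (II), $e=t^{-1/2}e_0(t)$ with $e_0$
holomorphic, and $h$ is a multiple of $t^{-1/2}e_0(0)$ plus a bounded term. In
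both cases, the leading term cancels since the form is alternating.

The 2-form $d(h,we)=(\overline{we},we)$ is a fixed constant times a
nonnegative density. By \eqref{est} and Stokes' theorem, its integral vanishes.
So $w=0$. If $j$ is constant, the conjugate argument gives $\varphi=0$.

Otherwise, $(h,e)$ is now holomorphic and extends by \eqref{est} to a section of
the negative bundle $K_S|_T$. So $(h,e)=0$, and $h$ is locally $\psi e$ for a
function $\psi$. As $j$ varies, the derivative of $e$ is generically independent
of $e$. The equation $dh=\varphi e$ forces $\psi=0$.
\end{proof}

If $\Phi$ were not surjective, the real part of some class $[we]$ with $w\neq0$
would vanish. Lemma \ref{exact} therefore proves the first claim of Proposition
\ref{rigid}.

\subsection{Nonconstant $j$}
Let $T$ move with a parameter $\epsilon$ in the direction $v\in H^0(\cN)$, and
extend $w\in H^0(\cN)$ to the family. For $\lambda\in\Lambda_0$, the number
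$Q_\lambda(v,w)$ is, up to a constant, the pairing of $\lambda$ with the
derivative of the class $[we]$.

Away from $Z$, there is a unique lift $\xi$ of $\partial_\epsilon$ to the family
of curves whose image in $T_S$ lies in $\cF$. On $T\setminus(\Delta\cup Z)$, the
derivative of $[we]$ is represented by the Lie derivative along $\xi$. Since $e$
is horizontal along $\cF$, the Lie derivative has the form $\varphi_{v,w}\,e$
with $\varphi_{v,w}$ holomorphic on $T\setminus Z$.

Near $z\in Z$, write $\xi=\partial_\epsilon+g\,\partial_t$. Then
$$\varphi_{v,w}\,e=\partial_\epsilon(we)+d\big(g\,\iota_{\partial_t}we\big)\,.$$
At a point of kind (I), $g$ has at most a simple pole, with residue a fixed
nonzero multiple of $v(z)$. At a point of kind (II), we take $t$ to be an
equation of $\Delta$. Then $g$ is holomorphic, $g(z)$ is a fixed nonzero
multiple of $v(z)$, and $e=t^{-1/2}e_0$. In both cases, $\varphi_{v,w}$ has at
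most the pole allowed by Lemma \ref{exact}. The leading coefficient is a fixed
nonzero multiple of $v(z)w(z)$.

Suppose a tensor $\sum v_i\otimes w_i$ is annihilated by $Q_\lambda$ for all
$\lambda\in\Lambda_0$. The annihilator of $\Lambda_0$ in
$H^1(T\setminus\Delta,\VV_\C^\vee)$ consists of the classes
$[w'e]+[\overline{w''e}]$ with $w',w''\in H^0(\cN)$. By Lemma \ref{exact},
$\sum\varphi_{v_i,w_i}$ has no poles. Hence
$$\sum v_i(z)w_i(z)=0\ \ \text{for all } z\in Z\,.$$
Dually, each form $v(z)w(z)$ lies in the complex span of the forms $Q_\lambda$.
By \eqref{many}, we can add $\chi-1$ of them, and the sum is nondegenerate. The
polynomial $\det Q_\lambda$ is thus nonzero on $\Lambda_0\otimes\C$, and so also
on $\Lambda_0$.

\subsection{Constant $j$}\label{iso}
Here, $K_S$ has a logarithmic connection $\nabla$ whose horizontal sections are
exactly the sections of $\VV_\R$. Let $r=\Delta\cdot T$. Since $H^0(\cF|_T)=0$,
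Riemann-Roch gives
$$k=h^1(\cF|_T)=r-\chi-2=\deg\big(\omega_T(\Delta)\otimes K_S\big)\,.$$
Every section $\eta$ of $\omega_T(\Delta)\otimes K_S$ has holomorphic local
primitives $\nu_\alpha$, because the residues of $\nabla$ lie strictly between 0
and 1. The primitives form a real section.

The connection lifts $\cF$ to the affine bundle, so $\cN_C$ is the quotient of
$\cF\oplus K_S$ by the graph of $\eta$ over $T_T(-\Delta)\subset\cF|_T$. By
Serre duality, $H^1(\cN_C)$ is dual to the space of pairs
$$(\alpha,w)\in H^0(\cF^\vee\otimes\omega_T)\oplus H^0(\cN)\,,\ \ \
\overline\alpha+w\eta=0\,,$$
where $\overline\alpha\in H^0(\omega_T^2(\Delta))$ denotes the restriction of
$\alpha$. The restriction map is injective since $\cN^{-1}\otimes\omega_T$ is
negative. Its image has dimension $k$. Choose $k$ points of $T$ imposing
independent conditions on the image, and choose $\eta\neq0$ vanishing at them.
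The equation then forces $\alpha=0$ and $w=0$. The proof of Proposition
\ref{rigid} is complete. \qed

\subsection{Slopes}\label{slope}
Let $\nu$ be a real section, and let $p\in T\setminus\Delta$ lie in a single
chart. After subtracting a flat section in that chart, and changing the cocycle
accordingly, we may assume $\nu(p)=0$. The derivative of $\nu$ at $p$ is then the
{\em slope}. The slope is real analytic in $p$.

If $\nu$ is rigid, the slope is nonzero on a dense open set. Otherwise, each
$\nu_\alpha$ would be flat and would extend to $U_\alpha$ by fact (a). The curve
$C$ would lie in a section of $A(\lambda)$ over $U$, and would move with $T$.

\section{Proof of Theorem \ref{growth}}\label{chains}

\subsection{Two curves meeting three times}
Let $\nu$ be a rigid real section over $T$. For $q\in T$, there is a unique
meromorphic section of $\cN_C$ whose only pole is a simple pole at $q$ with a
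given unit residue in $K_S$. Its image in $\cN$ is a holomorphic section
$H(\cdot,q)$. By \eqref{ext},
$$H(p,q)=\pm\, Q_\lambda^{-1}(\mathrm{ev}_p,\mathrm{ev}_q)\,.$$
For general $p$ and $q$, we have
\begin{equation}\label{minor}
H(p,p)H(q,q)-H(p,q)^2\neq0\,.
\end{equation}
Otherwise all the sections $H(\cdot,q)$ would be proportional, whereas they span
$H^0(\cN)$.

Take two general curves $T,T'\in\cT$ with rigid real sections $\nu,\nu'$. Select
three points $p_1,p_2,p_3\notin\Delta$ at which $T$ and $T'$ cross transversely.
Since $\Phi$ is surjective, the spaces $\Lambda_0$ form a vector bundle over
$\cT$, so rigid real sections persist when the curves move. By moving first $T$
and then $T'$, we arrange that
\begin{enumerate}
\item[$\bullet$] the slope $\ell_k$ of $\nu'$ at $p_k$ is nonzero for each $k$,
\item[$\bullet$] condition \eqref{minor} holds on $T$ for each pair
$p_k\neq p_l$.
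\end{enumerate}
Let $B$ be the nodal curve obtained by gluing $T$ to $T'$ at the three points.
Normalize $\nu$ and $\nu'$ to vanish at the nodes as in Section \ref{slope}. The
cocycles $\lambda$ and $\lambda'$ then extend by zero to $U$. For $t>0$, let
$$\lambda_0=\lambda+t\lambda'\,.$$
The sections $\nu$ and $t\nu'$ are rigid curves $C,C'\subset A(\lambda_0)$ which
meet at three nodes.

At each node, choose coordinates $x,y$ on $U$ with $T=\{y=0\}$ and
$T'=\{x=0\}$, and a linear fiber coordinate $w$. With
$$z=w-\nu(x)-t\nu'(y)\,,$$
the curves $C$ and $C'$ are the $x$-axis and the $y$-axis of the coordinates
$(x,y,z)$.

\subsection{Chains}
Consider a word $k_1,\ldots,k_{2m}$ in the letters $1,2,3$ in which consecutive
letters are distinct. The word determines a chain of $2m+1$ curves
$$C',\ C,\ C',\ \ldots,\ C,\ C'$$
whose $i^{th}$ node lies over $p_{k_i}$. The chain is a stable map of genus 0 to
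$A(\lambda_0)$. There are $3\cdot2^{2m-1}$ words.

Let $s\in\C^{2m}$. By rigidity, each component of the chain carries a unique
meromorphic normal vector field whose only poles are at its nodes, with polar
part at the $i^{th}$ node equal to
$$\frac{s_i}{x}\,\partial_y\ \ \text{on } C\,,\ \ \ \ \
\frac{s_i}{y}\,\partial_x\ \ \text{on } C'\,.$$
The $z$-components are holomorphic at the node. Let $(\mathsf{M}s)_i$ be the
value of the $z$-component on $C$ minus the value on $C'$. We give $\C^{2m}$ the
supremum norm.

\begin{Lemma}\label{block}
As $t\to\infty$, we have $t^{-2}\,\mathsf{M}=\mathsf{D}+O(1/t)$ in the operator
norm, uniformly in the word. Here, $\mathsf{D}$ is block diagonal, with the
invertible block
$$-\big(\ell_k\,H(p_k,p_l)\,\ell_l\big)_{k,l}$$
for the two nodes of each copy of $C$.
\end{Lemma}

\begin{proof}
We use the coordinates $(x,y,w)$. On $C$, write the normal field as $(h,w)$ with
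$h$ the $y$-component. The residue at $p_l$ is the corresponding entry of $s$
times $(1,t\ell_l)$, and the $z$-component at $p_k$ is $w-t\ell_kh$. The only
term quadratic in $t$ is the stated one. On $C'$, we divide the fiber coordinate
by $t$ to obtain the fixed section $\nu'$. The residues are then bounded, so the
contribution of $C'$ to the $z$-component is $O(t)$. Each row of $\mathsf{M}$
has at most three nonzero entries, drawn from a finite list.
\end{proof}

Choose $\delta^0\in\C^3$ so that the inverse of each of the three blocks sends
$(\delta^0_k,\delta^0_l)$ to a vector with both entries nonzero. For a given
word, we view elements $\delta\in\C^3$ as vectors $(\delta_{k_i})\in\C^{2m}$.
We now fix $t$ large. By Lemma \ref{block}, uniformly in the word,
\begin{equation}\label{unif}
\|\mathsf{M}^{-1}\|\ \text{is bounded}\,,\ \ \ \
\min_i|(\mathsf{M}^{-1}\delta^0)_i|\ \text{is bounded away from } 0\,.
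\end{equation}

\subsection{Gluing}
The continuous lifts of $T$ and $T'$ can be made to agree at the nodes, since
the fibers are connected. Let $\tau$ be the resulting cocycle on $U$. Let $E$ be
the complex span of $\tau$ and the real cocycles. The 3-folds
$$A_\epsilon=A(\lambda_0+\epsilon)\,,\ \ \ \epsilon\in E\,,$$
form a holomorphic family, and the coordinates $(x,y,z)$ are defined on each of
them. The rigid curves $C$ and $C'$ deform separately to $A_\epsilon$. Let
$\delta_k(\epsilon)$ be the difference of their $z$-coordinates at the $k^{th}$
node, to first order in $\epsilon$. We obtain a linear map
$$\delta:E\to\C^3\,.$$
The map $\delta$ is already surjective on real cocycles. Indeed, we may add any
flat section to $t\nu'$ in the chart at one node, at the cost of changing the
cocycle along $T'$.

\begin{Lemma}\label{glue}
There is an $\epsilon_0>0$, independent of the word, such that every chain
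deforms to a stable map to $A_\epsilon$ for $|\epsilon|<\epsilon_0$. The deformed
map has no first order deformations, lies within distance $O(|\epsilon|^{1/2})$
of the chain, and has smoothing parameters
$$s=-\mathsf{M}^{-1}\delta(\epsilon)+O(|\epsilon|^2)\,.$$
The implied constants are independent of the word.
\end{Lemma}

\begin{proof}
We may assume the coordinates $x,y$ are defined on disjoint polydisks of radius
2. On each component of the chain, add one or two markings to reach three
special points. Remove the open disks of radius $1/2$ about the nodes of the
component, and call the remainder a {\em piece}. There are finitely many types
of pieces.

A piece lies in an open Riemann surface, which has a holomorphic tubular
neighborhood in the total space of the family \cite{Siu}. Hence the maps from
the piece to $A_\epsilon$ near the inclusion, continuous and holomorphic in the
interior, are parameterized by a ball in a Banach space of sections of the
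tangent bundle of $A_0$. We require the markings to map to fixed hypersurfaces
transverse to the curve.

For each node, we take as unknowns a small number $s_i$ and a map from the neck
$$\{\,\xi\eta=s_i\,,\ |\xi|\leq1\,,\ |\eta|\leq1\,\}$$
to $\C^3$ of the form
$$(\xi,\eta,0)+g_0+g_+(\xi)+g_-(\eta)\,.$$
Here, $g_0$ is constant, and $g_\pm$ lie in the disk algebra and vanish at 0. The
equations state that the maps on the pieces and on the necks agree on the annuli
$1/2\leq|\xi|\leq1$ and $1/2\leq|\eta|\leq1$. Each equation involves one piece
and one neck, and is holomorphic in the unknowns and in $\epsilon$. Give the
products over all pieces, necks, and annuli the supremum norm. The equations then
define a holomorphic map of Banach spaces on a ball, and both the radius and the
bound of the map are independent of the word.

Consider the linearized equations at the chain, with an arbitrary right side. For
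given $s$, they are a Cousin problem on each component for the bundle
$\cO(2)\oplus\cO(-1)\oplus\cO(-1)$, together with the condition that the two
values of $g_0$ at each node agree. The Cousin problem determines the normal
part of the solution. The tangential part is determined once its values at the
three special points are prescribed. At a node, we may thus prescribe the
$x$-component on $C$ and the $y$-component on $C'$, and these components are
matched in exactly one way. Matching the $z$-components gives an equation
$$\mathsf{M}s=r\,,$$
where $r_i$ is a bounded linear function of the right side on the two adjacent
components. By \eqref{unif}, the linearization has a uniformly bounded inverse.

The Cauchy estimates and the contraction principle now give a solution of size
$O(|\epsilon|)$ for $\epsilon$ in a ball of uniform radius. The first order term
satisfies $\mathsf{M}s+\delta(\epsilon)=0$. A point of a neck is within
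$|s_i|^{1/2}$ of an axis, which gives the distance estimate.

The linearization remains invertible at the solution. In particular, no nonzero
variation of $s$ induces the trivial deformation of the pointed domain. There
are $2m$ parameters and $2m+3$ markings, so the parameters $s$ are versal. Every
first order deformation of the stable map therefore solves the linearized
equations, and must vanish.
\end{proof}

\subsection{The count}
Choose a real cocycle $\mu$ with $\delta(\mu)=\delta^0$. For large $N$, let
$\lambda_N$ be an integral cocycle at bounded distance from
$N\lambda_0+\sqrt N\mu$, and set
$$\epsilon=\frac{\tau+\lambda_N}{N}-\lambda_0=\frac{\mu}{\sqrt N}+O(1/N)\,.$$
Lemma \ref{glue} gives
$$s=-\frac{1}{\sqrt N}\,\mathsf{M}^{-1}\delta^0+O(1/N)\,.$$
By \eqref{unif}, we can fix a single large $N$ for which every node of every
chain is smoothed. Each word then yields a map $\PP^1\to A_\epsilon$ whose normal
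sheaf has no sections. Composing with
$$A_\epsilon\cong A(\tau+\lambda_N)\ \stackrel{\mathrm{Exp}}{\longrightarrow}\ X\,,$$
we obtain a map to $X$ with the same normal sheaf. The sheaf has no torsion and
has degree $-2$, so the image is a rigid rational curve.

All the maps lie in a fixed compact neighborhood $Y\subset A_\epsilon$ with the
homotopy type of $C\cup C'$. A word of length $2m$ has class
$m[C]+(m+1)[C']$ in $Y$. Its degree in $X$ is therefore at most $c_1m$ for a
constant $c_1$.

The universal cover of $Y$ is a thickened tree of copies of $C$ and $C'$. The
lift of the map associated to a word follows the path described by the word.
Hence the map to $Y$ determines the word up to reversal. The fibers of the local
isomorphism $\mathrm{Exp}$ meet $Y$ in at most $c_2$ points, so a map
$\PP^1\to X$ has at most $c_2$ lifts to $Y$. We conclude
$$\mathsf{R}_X(c_1m)\ \geq\ \frac{3\cdot4^{m-1}}{c_2}\,.$$
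Theorem \ref{growth} is proven for all admissible fibrations. \qed

\section{Proof of Theorem \ref{runge}}\label{combs}

\subsection{Overview}
Now $S$ is nonsingular and $\pi:X\to S$ is flat. We first approximate
$\pi\circ u$ by a rational curve $B_0$ in $S$. Over $B_0$, the disk is
approximated by the exponential of a meromorphic section $\sigma$. The
exponential has essential singularities at the poles of $\sigma$. We remove each
singularity by attaching a curve of $\cT$ carrying a very large real section.

\subsection{Teeth}
For $T\in\cT$ and $p\in T\setminus\Delta$, let
$$\Lambda(T,p)=H^1_c(T\setminus(\Delta\cup p),\VV)/\text{torsion}\,.$$
We represent classes by cocycles via a choice of representatives for a basis.
By Proposition \ref{rigid} and the isomorphism of $\VV_\R$ with $K_S$ at $p$, the
map
\begin{equation}\label{surj}
\Lambda(T,p)_\R\to H^1(T,K_S(-p))
\end{equation}
is surjective. The kernel consists of the classes of real sections which vanish
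at $p$.

A {\em tooth} is a triple $(T,p,\lambda)$ with $\lambda$ in the kernel, for which
the real section is rigid and has nonzero slope at $p$. A tooth is
{\em irrational} if the coordinates of $\lambda$ are linearly independent over
$\Q$.

\begin{Lemma}\label{teeth}
There is a nonempty open set $O\subset S\setminus\Delta$ such that almost every
point of $O$ is the marked point of irrational teeth with infinitely many tangent
directions.
\end{Lemma}

\begin{proof}
Teeth exist by Proposition \ref{rigid} and Section \ref{slope}. For fixed
$\lambda$, the vanishing of \eqref{surj} imposes $\chi$ equations on the $\chi$
parameters of $(T,p)$. The equations are nondegenerate at a tooth: rigidity
prevents $T$ from moving to first order, and the nonzero slope then fixes $p$.
The space of teeth is therefore locally a graph over an open subset of
$\Lambda(T,p)_\R$, and almost every tooth is irrational.

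By the surjectivity of \eqref{surj}, the space of teeth submerses onto an open
set of pairs $(T,p)$, and hence onto an open subset of $\PP(T_S)$. Fubini's
theorem completes the proof.
\end{proof}

\subsection{Lifting near the disk}\label{near}
The graph of $u$ has a holomorphic tubular neighborhood \cite{Siu}, so we can put
$u$ in general position by a small perturbation. By flatness, we may assume:
\begin{enumerate}
\item[$\bullet$] $\pi\circ u$ is an immersion of $K$ into $S^\circ$,
\item[$\bullet$] $u$ meets the reduced divisor $\pi^{-1}(\Delta)$ transversely, at
interior points $P$ of $K$ whose images are general points of the components.
\end{enumerate}
Near $u(P)$, there are coordinates $(x,y,w)$ in which $\pi=(x^k,y)$. Here,
$k=k_P$ is the multiplicity of the component, and $\pi\circ u$ has contact of
order $k$ with $\Delta$ at $P$.

Let $F$ be a map close to $\pi\circ u$ on a neighborhood of $K$, with a point of
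contact of order $k_P$ near each $P$. We again denote the contact points by $P$.
Then $F$ has a lift $u_F$ close to $u$ which depends holomorphically on $F$. To
construct the lift, choose small surfaces through the points $u(t)$, holomorphic
in $t$ and transverse to the reduced fibers of $\pi$. Away from the points $P$,
the value $F(t)$ lifts uniquely to the surface through $u(t)$. Near $P$, we
extract the $k^{th}$ root of the first coordinate of $F$, as permitted by the
contact condition.

The vertical field associated to a generator of $K_S$ is a unit times
$x^{k-1}\partial_w$, and its flow preserves $x$. Define
$$\cL=F^*K_S\Big(\sum(k_P-1)P\Big)\,.$$
For every small section $\eta$ of $\cL$ over $K$, the map $\exp(\eta)u_F$ is
then holomorphic and close to $u_F$. Conversely, every lift near $u_F$ has this
form.

\subsection{The handle}
We use the following property of a nonsingular projective rational variety $S$,
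see \cite{BW} or \cite[Corollary 3.5]{FL}. A holomorphic map to $S$ from a
neighborhood of finitely many disjoint closed disks in $\C$ is a uniform limit on
the disks of morphisms $\PP^1\to S$ having the same jets, to given orders, at
finitely many given points.

Approximate $\pi\circ u$ by a morphism $f$ with the same $(k_P-1)$-jets at the
points $P$. By adding three disks, we may prescribe arbitrary values in $O$ at
three further points. By Sard's theorem, we can choose $f$ so that the sections of
$$f^*T_S\Big(-\sum k_PP\Big)$$
take arbitrary values at the three points. All summands of the bundle then have
degree at least 2. A general small deformation of $f$ with the same jets is an
immersion into $S^\circ$, transverse to $\Delta$ away from the points $P$.

For such a map, define $\cL$ as above on all of $\PP^1$. Let
$$\cN_0=\omega_{\PP^1}\otimes\cL^{-1}$$
be the normal bundle twisted by $-\sum(k_P-1)P$. Its degree $n$ is nonnegative,
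and $\cL$ has degree $-n-2$. By fact (a), a single-valued period would be a
section of $\cL$. So Lemma \ref{lift} applies to the lift $u_f$, together with
arbitrary local sections near the other points of $\Delta$.

Replace $f$ by the cover given by Lemma \ref{lift}, and replace $K$ and $u$ by
their pull-backs. Nothing is lost, since a branch of the inverse of the cover
over the original disks is a limit of rational functions. Deform once more with
fixed jets. We obtain an immersed curve $B_0$, with the properties of the
previous paragraph, on which $u_f$ extends to a continuous lift. By Fubini's
theorem, we may also assume that a set of points of positive measure in
$B_0\setminus K$ satisfies the conclusion of Lemma \ref{teeth}. Call these points
{\em allowed}.

As in Section \ref{affine}, the continuous lift defines a cocycle $\tau$ on
$B_0$ with values in $\cL$. We take a chart $U_0\supset K$ with lift $u_0=u_f$,
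and require the overlaps to avoid $K$.

\begin{Lemma}\label{sigma}
There is a meromorphic cochain $\sigma$ of $\cL$ with coboundary $\tau$ such that
$\sigma_0$ is arbitrarily small on $K$. The poles of $\sigma$ are simple poles
with nonzero residues at allowed points $a_1,\ldots,a_m$, where $m-(n+1)$ is
positive and even.
\end{Lemma}

\begin{proof}
Twisting by $n+1$ allowed points turns $\cL$ into $\cO(-1)$. So $\tau$ has a
primitive with at most simple poles at those points. The sections of $\cO(-1)$
with one more simple pole at an allowed point are Cauchy kernels. They span a
dense subspace of the sections holomorphic near $K$. Indeed, the Cauchy transform
of an annihilating measure vanishes at the allowed points, and hence on the
connected complement of $K$. Subtracting a finite sum of kernels makes
$\sigma_0$ small. Finally, add allowed points to obtain the required $m$, and add
a small general section of $\cL(\sum a_i)$ to make all the residues nonzero.
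\end{proof}

\subsection{The comb}
Attach to $B_0$ at each $a_i$ an irrational tooth $(T_i,p_i,\lambda_i)$ transverse
to $B_0$. Let $\nu_i$ be the real section and $\ell_i\neq0$ its slope. Let $B$ be
the resulting comb. The definition of $\cL$ extends to $B$, and $\cL$ is negative
on every component.

The deformations of $B\to S$ preserving the contact orders are governed by the
line bundle $\omega_B\otimes\cL^{-1}$, which has no $H^1$. They are parameterized
by a small ball $M$ of dimension $h^1(B,\cL)$. Let $\cB\to M$ be the universal
curve. The smoothing parameters $s_1,\ldots,s_m$ have independent differentials
on $M$, because $\cN_0$ and the normal bundles of the teeth have no $H^1$.

The bundle $\cL$ and the cocycles $\lambda_i$ extend to $\cB$. The continuous
lifts of $B_0$ and of the teeth can be joined at the nodes. By Section
\ref{near}, the local lifts $u_\alpha$ and the cocycle $\tau$ therefore also
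extend to $\cB$.

Choose a divisor $D\subset\cB$, consisting of disjoint sections away from $K$ and
the nodes, for which $\cL(D)$ has degree $-1$ on $B_0$ and degree 0 on each
tooth. Then $\cL(D)$ has no cohomology on the fibers. Every cocycle $\theta$ of
$\cL$ is thus the coboundary of a unique cochain $\nu(\theta)$ of $\cL(D)$ on
$\cB$. The polar parts along $D$ define a holomorphic map
$$\Phi(\theta):M\to\C^{\deg D}\,,\ \ \ \deg D=\dim M\,,$$
which depends linearly on $\theta$. On the central fiber, $\nu(\lambda_i)$ equals
$\nu_i$ on $T_i$ and 0 elsewhere. In particular, $\Phi(\lambda_i)(0)=0$.

\begin{Lemma}\label{comb}
For a nonempty open set of positive weights $t_i$, the differential of
$\Phi(\lambda)$ at $0$ is invertible, where $\lambda=\sum t_i\lambda_i$.
\end{Lemma}

\begin{proof}
Let $b\in T_0M$. Near $a_i$, take coordinates on $S$ with $B_0=\{y=0\}$ and
$T_i=\{x=0\}$. To first order in the direction $b$, the curve and the cochain are
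$$xy=\epsilon\,v(x,y)\,,\ \ \ \ \nu(\lambda)=t_i\nu_i(y)+\epsilon\,G(x,y)\,,$$
with $v(0,0)=ds_i(b)$. Along $B_0$, let $h$ be the normal displacement, and let
$w$ be the derivative of $\nu(\lambda)$. Then
\begin{equation}\label{res}
h=\frac{v(x,0)}{x}\,,\ \ \ \ w=t_i\ell_i\,h+G(x,0)\,.
\end{equation}

Suppose $b$ is in the kernel. There are then no poles along $D$, so
$$(h,w)\in H^0\Big(\cN_0\big(\textstyle\sum a_i\big)\Big)\oplus
H^0\Big(\cL|_{B_0}\big(\textstyle\sum a_i\big)\Big)\,.$$
Along $T_i$, we obtain a meromorphic normal field of the rigid section $\nu_i$,
equal to $(v(0,y)/y,\ G(0,y)/t_i)$ near the node. By rigidity, the field is
determined by its residue. Hence $G(0,0)=t_i\kappa_i\,v(0,0)$ for a constant
$\kappa_i$ independent of the weights. Denote the constant terms of the Laurent
expansions at $a_i$ by $h_0$ and $w_0$. We find
$$\mathrm{Res}\,w=t_i\ell_i\,\mathrm{Res}\,h\,,\ \ \ \
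w_0=t_i\big(\ell_ih_0+\kappa_i\,\mathrm{Res}\,h\big)\,.$$
As $t_i\to0$, the two equations converge to the condition that $w$ vanishes at
$a_i$. As $t_i\to\infty$, they converge to the condition that $h$ vanishes at
$a_i$.

Let $t_i\to\infty$ for $(m+n+1)/2$ of the indices, and let $t_i\to0$ for the
others. The limiting equations make each of $h$ and $w$ a section of a line
bundle of degree $-1$. They have only the zero solution, and the same holds for
weights near the limit. Then $h=0$, so $ds_i(b)=0$ for all $i$. The normal fields
along the teeth vanish by rigidity, and $b=0$.
\end{proof}

\subsection{Smoothing the comb}
Fix weights as in Lemma \ref{comb}. Since the teeth are irrational, we can
require the coordinates of $\lambda$ in the lattice
$$\Lambda=\bigoplus\Lambda(T_i,p_i)$$
to be linearly independent over $\Q$. Choose $b\in T_0M$ satisfying
$$t_i\ell_i\,ds_i(b)=\mathrm{Res}_{a_i}\sigma\neq0\ \ \ \text{for all } i\,.$$
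Let $w$ again be the derivative of $\nu(\lambda)$ along $B_0$ in the direction
$b$. By \eqref{res}, the cochains $w+\nu(\tau)$ and $\sigma$ on $B_0$ have the
same poles at the nodes. They also have the same coboundary. Their difference is
a section of $\cL(D)|_{B_0}\cong\cO(-1)$, so
\begin{equation}\label{lim}
w+\nu(\tau)=\sigma\ \ \text{on } B_0\,.
\end{equation}
In particular, the entries of the vector $d\Phi(\lambda)(b)+\Phi(\tau)(0)$
belonging to $D\cap B_0$ vanish.

For $\mu\in\Lambda_\R$, the cochain $\nu(\mu)$ vanishes on $B_0$, as it restricts
to a section of $\cO(-1)$. The polar parts on $T_i$ represent the image of $\mu$
under \eqref{surj}. By surjectivity, we can choose $\mu$ satisfying
\begin{equation}\label{lin}
d\Phi(\lambda)(b)+\Phi(\tau+\mu)(0)=0\,.
\end{equation}

By Kronecker's theorem, there are real numbers $N\to\infty$ and integral classes
$$\lambda_N=N\lambda+\mu+o(1)\ \in\Lambda\,.$$
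Identify $M$ with a ball in $T_0M$. The maps $b'\mapsto\Phi(\tau+\lambda_N)(b'/N)$
converge uniformly on compact sets to the invertible affine map
$$b'\mapsto d\Phi(\lambda)(b')+\Phi(\tau+\mu)(0)\,.$$
By \eqref{lin}, $\Phi(\tau+\lambda_N)$ has a nondegenerate zero $b_N$ with
$Nb_N\to b$. Since $ds_i(b)\neq0$ for all $i$, the fiber of $\cB$ over $b_N$ is
$\PP^1$ for large $N$.

On the fiber over $b_N$, the cochain $\nu=\nu(\tau+\lambda_N)$ is holomorphic. By
\eqref{lim}, $\nu_0$ converges on $K$ to the small section $\sigma_0$. As
$\lambda_N$ is integral, the maps $\exp(\nu_\alpha)u_\alpha$ glue to a morphism
from $\PP^1$ to $X$ which is close to $u$ on a copy of $K$. By the classical
Runge theorem, the inclusion of the copy of $K$ in $\PP^1$ is a limit of rational
functions. Composition gives the morphism $\phi$.

It remains to check rigidity. By Section \ref{near}, the normal bundle of the
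curve in $X$ is an extension of $\omega\otimes\cL^{-1}$ by $\cL$. The connecting
map is, up to sign, the differential of $\Phi(\tau+\lambda_N)$ at $b_N$, which is
invertible. The proof of Theorem \ref{runge} is complete. \qed

\section{Proof of Theorem \ref{all}}\label{flops}

\subsection{Equidimensional models}
By results of Nakayama \cite[Theorem A.1]{Nak} and Grassi \cite{Gra}, a genus 1
fibration of a non-uniruled 3-fold is birational to an equidimensional fibration
of a minimal model over a log terminal surface. The minimal models of $X$ are
obtained by flops and are nonsingular \cite{Flops}. We may therefore assume
$$\pi:X\to S$$
is equidimensional and $S$ has quotient singularities.

Removing finitely many fibers leaves $X$ simply connected. So the nonsingular
locus of $S$ is simply connected. The discriminant is a section of $-12K_S$. If
it had no zeros, $K_S$ would be trivial on the nonsingular locus and would give a
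holomorphic 2-form on $X$. But $h^{2,0}(X)=h^{1,0}(X)=0$. Hence $K_S$ is not
pseudoeffective, and $S$ is rational.

\subsection{Proof of (i)}
By Section \ref{chains}, we need only find a birational contraction $S\to S'$
over which the fibration is admissible. The minimal model program for $S$ leads
to two cases.

\vspace{8pt}
\noindent{\bf Case I.} $S$ contracts to a log del Pezzo surface $S'$ of Picard
rank 1.
\vspace{8pt}

By Keel and McKernan \cite{KM}, the nonsingular locus of $S'$ is rationally
connected. A single very free curve spans $N_1(S')_\Q$.

\vspace{8pt}
\noindent{\bf Case II.} There is a morphism $S\to\PP^1$ with general fiber
$\PP^1$.
\vspace{8pt}

Let $m_c$ and $M_c$ be the least and the greatest multiplicities of components of
the fiber over $c$. The fiber of $X\to\PP^1$ over $c$ has log canonical threshold
at most $1/M_c$. The moduli part of the canonical bundle formula has nonnegative
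degree \cite{Amb}, so
$$\sum_c\Big(1-\frac{1}{m_c}\Big)\ \leq\ \sum_c\Big(1-\frac{1}{M_c}\Big)\ \leq\ 2\,.$$
If the first sum equals 2, then $m_c=M_c$ for all $c$. There are then at least
three multiple fibers, which is impossible for a surface with simply connected
nonsingular locus. Hence the first sum is less than 2. So there is a finite map
$\rho:\PP^1\to\PP^1$ whose ramification indices over each $c$ are divisible by
$m_c$.

In each fiber, contract all components except one of multiplicity $m_c$. We
obtain a projective surface $S'$ of Picard rank 2 with rational singularities.
Near every point of $\PP^1$, the map $\rho$ lifts to an arc through a general
point of the corresponding fiber of $S'$. The pull-back of $S'$ via $\rho$ is
birationally ruled. By weak approximation, $\rho$ has global lifts which avoid
any given finite subset of $S'$ and pass through two general points. We obtain a
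very free curve in the nonsingular locus. Smoothing its union with a general
fiber gives a second one, and the two classes span $N_1(S')_\Q$. \qed

\subsection{Proof of (ii)}
We claim $S$ is nonsingular if $\pi$ has a rational section. Write a germ of $S$
as $\C^2/G$ with $G$ acting freely away from the origin. Let $\widetilde X$ be the
normalized pull-back of $X$ to the germ $\C^2$. Since $\pi$ is equidimensional,
$\widetilde X\to X$ is \'etale in codimension 1, and hence \'etale. So $G$ acts
freely on $\widetilde X$.

The section gives an equivariant meromorphic map $\C^2\dashrightarrow\widetilde X$,
which is resolved by equivariant blow-ups of points. A cyclic subgroup of $G$
retains a fixed point on each blow-up, and therefore has a fixed point on
$\widetilde X$. So $G$ is trivial.

The surface $S$ is thus nonsingular and rational, and $\pi$ is flat. Theorem
\ref{runge} applies to the equidimensional model. After a small perturbation, a
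disk in the original 3-fold misses the curves modified by the flops. The
approximating rational curves then transform back to approximations in the
original 3-fold. \qed

\end{document}
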